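\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

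\begin{document}

\title[Half-inverse problem in convex domains]
{The half-inverse spectral problem for Schr\"odinger operators
in generic convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-dimensional counterpart of the Hochstadt--Lieberman theorem.
For a generic smooth strictly convex planar domain, the Dirichlet spectrum
determines every continuous potential that agrees with a given smooth
function near the boundary. The layer in which the potential is known may be
arbitrarily thin, and a suitable arbitrarily sparse subsequence of the
eigenvalues is enough.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Om$ be a bounded planar domain with smooth boundary and let $q$ be a
bounded real-valued function on~$\Om$. The Dirichlet problem
\[
   -\Delta u+qu=\la u\quad\text{in }\Om,\qquad u=0\quad\text{on }\pa\Om
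\]
has discrete spectrum. Imagine that this spectrum has been measured and that
$q$ is known on some part of~$\Om$. Is $q$ then determined everywhere? With
an interval in place of $\Om$, this is the classical half-inverse spectral
problem.

Our purpose is to show that in a generic convex domain the answer is
affirmative as soon as $q$ is known, and smooth, in a layer along the
boundary, however thin. In particular, no two distinct continuous compactly
supported potentials in such a domain are isospectral. The unknown part of
the potential is not required to be symmetric, analytic or small, and no
information on the eigenfunctions is used.

Hochstadt and Lieberman~\cite{HL} proved that one spectrum and the potential
on one half of an interval determine it on the other half. Hald~\cite{Ha}
allowed interior discontinuities. Gesztesy and Simon~\cite{GS} and
Horv\'ath~\cite{Ho} found how the length of the known interval can be traded
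against the number of known eigenvalues. Hryniv and Mykytyuk~\cite{HM}, whose
paper is our starting point, treated potentials from $W_2^{-1}$ and described
the mixed data for which a solution exists. In dimension one the known half
cannot be shortened. Nor can it be replaced by two end intervals of almost
full total length, as reflection in the midpoint shows; see~\cite{MPZ}.

The multidimensional Borg--Levinson theorems use much more than one spectrum.
Nachman, Sylvester and Uhlmann~\cite{NSU} and Novikov~\cite{No} recover $q$
from the eigenvalues together with the normal derivatives of the
eigenfunctions, and Isozaki~\cite{Is} showed that finitely many of these data
may be omitted. When $q$ is known near the boundary, the normal derivatives
are needed on a part of the boundary only~\cite{BCY}. Kurylev, Lassas and
Weder~\cite{KLW} dispense with the eigenfunctions, but use the spectra of a
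whole family of Robin problems.

The known results for a single spectrum rely on special geometry; see the
survey~\cite{DH}. Guillemin and Kazhdan~\cite{GK} determined a smooth
potential on a closed negatively curved surface with simple length spectrum.
Eskin, Ralston and Trubowitz~\cite{ERT} studied flat tori. For billiard
tables, Popov and Topalov~\cite{PT} used quasimodes to obtain invariants of
continuous isospectral deformations of a potential or of a Robin coefficient.
Trace formulas give integrals of $q$ over periodic trajectories, and we do
not know whether these determine $q$ in a generic convex domain.

We obtain integrals over \emph{chords} instead. A stable billiard polygon
that runs close to the boundary carries pairs of eigenvalues which, up to
$O(\la^{-\infty})$, do not depend on the unknown part of~$q$. We use such a
pair as a detector. A first small deformation of the boundary moves all other
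eigenvalues away from it; this step is modelled on an argument of
Hassell~\cite{Has}. A second, much smaller and rapidly oscillating,
deformation makes the two eigenfunctions send a beam along a diagonal of the
polygon. The pair is then shifted by a multiple of the integral of the
unknown part of $q$ over that diagonal. Monotonicity of the eigenvalues in
$q$ and a category argument convert this into a statement about one domain
and all potentials at once.

Section~\ref{sec:form} contains the precise statements, and
Section~\ref{sec:poly} collects facts on billiard polygons and their
quasimodes. The key Theorem~\ref{thm:sep} is established in
Section~\ref{sec:sep}. Theorems~\ref{thm:main} and~\ref{thm:sparse} are
deduced from it in Section~\ref{sec:main}, which ends with an example. The
proof of Theorem~\ref{thm:two} is postponed to Appendix~\ref{sec:app}.

\section{Formulation of the main results}\label{sec:form}

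We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm
in $L_2$ of the domain or curve under consideration. Let $\fD$ be the set of
bounded convex domains in $\bR^2$ whose boundary is $C^\infty$-smooth and has
positive curvature. Support functions identify $\fD$ with an open subset of
$C^\infty(S^1)$, so that $\fD$ is a Baire space. A subset of $\fD$ is
\emph{residual} if it contains a countable intersection of open dense sets.

We fix a real-valued function $q_0\in C^\infty(\bR^2)$, the known part of the
potential; $q_0=0$ is allowed. For a bounded real-valued $v$, let $T(\Om,v)$
be the operator $-\Delta+q_0+v$ in $L_2(\Om)$ with the Dirichlet condition,
and let $\la_1(\Om,v)\le\la_2(\Om,v)\le\dots$ be its eigenvalues, repeated
according to multiplicity. By $C_c(\Om)$ we denote the set of real-valued
continuous functions with compact support in~$\Om$.

\begin{theorem}\label{thm:main}
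There is a residual set $\fD_0\subset\fD$ with the following property. If
$\Om\in\fD_0$, $v_1,v_2\in C_c(\Om)$, and
$\la_m(\Om,v_1)=\la_m(\Om,v_2)$ for all sufficiently large~$m$, then
$v_1=v_2$.
\end{theorem}

The set $\fD_0$ depends on $q_0$ only. It does not depend on $v_1,v_2$ or on
the distance from their supports to the boundary. Some domains have to be
excluded, see Example~\ref{ex}. In contrast to the one-dimensional case,
almost all eigenvalues can be discarded.

\begin{theorem}\label{thm:sparse}
Let $\Om\in\fD_0$ and let $(M_i)$ be any sequence of integers. There are
indices $m_1<m_2<\dots$ with $m_i\ge M_i$ such that the sequence
$(\la_{m_i}(\Om,v))_{i\ge1}$ determines $v\in C_c(\Om)$ uniquely.
\end{theorem}

Both results follow from a separation theorem, whose formulation needs two
definitions. Let $x_1,\dots,x_d$ be points of $\pa\Om$ in counterclockwise
order, with indices taken modulo~$d$. Let $\ga$ be the polygon with these
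vertices and $|\ga|$ its perimeter. The \emph{mesh} of $\ga$ is the length of
the longest arc of $\pa\Om$ between consecutive vertices.

\begin{definition}\label{def:adm}
The polygon $\ga$ is \emph{admissible} if
\begin{itemize}
\item[(a)] it is a periodic billiard trajectory;
\item[(b)] its linearized return map has eigenvalues $e^{\pm i\al}$ with
$\al/\pi$ real and irrational;
\item[(c)] a broken line $x_lx_jx_i$ with $i,l\ne j$ (possibly $i=l$) obeys
the law of reflection at $x_j$ only if $\{i,l\}=\{j-1,j+1\}$.
\end{itemize}
Let $\theta_j$ be the acute angle between the tangent at $x_j$ and the sides
of~$\ga$. A diagonal of $\ga$ is \emph{steep} if, at both its endpoints
$x_j$, the angle $\vartheta_j$ that it makes with the tangent satisfies
$2\cos\theta_j-|\cos\vartheta_j|>1$.
\end{definition}

\begin{definition}
A \emph{bracket} is a pair $\bp=(p^-,p^+)$ of real-valued functions from
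$C_c^\infty(\bR^2)$ with $p^-\le p^+$. Its \emph{width} is $\max(p^+-p^-)$.
A domain $\Om$ \emph{separates} the brackets $\bp_1,\bp_2$ \emph{at the
index}~$m$ if it contains their supports and the two intervals
$[\la_m(\Om,p_i^-),\la_m(\Om,p_i^+)]$, $i=1,2$, are disjoint.
\end{definition}

In this case the min-max principle gives $\la_m(\Om,v_1)\ne\la_m(\Om,v_2)$
for all $v_1,v_2$ with $p_i^-\le v_i\le p_i^+$.

\begin{theorem}\label{thm:sep}
Let $\ga$ be an admissible polygon in $\Om\in\fD$, $\Gamma$ a steep diagonal
of $\ga$, and $K$ a compact set in the interior of~$\ga$. There is $\eta>0$
with the following property. If $\bp_1,\bp_2$ are brackets of width at most
$\eta$ supported in $K$ and
\[
   \int_\Gamma(p_2^--p_1^+)\,ds>0,
\]
then every neighbourhood of $\Om$ in $\fD$ contains domains that separate
$\bp_1$ and $\bp_2$ at arbitrarily large indices.
\end{theorem}

It is essential that $\eta$ does not depend on the neighbourhood.

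\section{Billiard polygons and quasimodes}\label{sec:poly}

\begin{lemma}\label{lem:poly}
The domains that have admissible polygons of arbitrarily small mesh form a
residual subset of~$\fD$.
\end{lemma}

\begin{proof}
Fix $\rho>0$. Let $\mathfrak O$ consist of the domains having a polygon of
mesh less than $\rho$ that satisfies (a) and (c) and whose linearized return
map has trace in $(-2,2)$. This set is open by the implicit function theorem.
We show that it is dense.

In Lazutkin's coordinates~\cite{La}, $\xi\in\bR/\bZ$ and $y\ge0$ small, the
billiard map is $(\xi,y)\mapsto(\xi+y+y^3f,\,y+y^4g)$ with smooth $f$
and~$g$. Put $y=\bar y/d$. On the set $\frac12\le\bar y\le2$, the $d$-th
iterate equals $(\xi+\bar y,\bar y)+O(d^{-2})$ in the $C^1$-norm. Hence for
large $d$ the points whose first coordinate advances by exactly $1$ form the
graph of a function $F(\xi)$, which is mapped onto the graph of some $F+F_1$.
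Since the map preserves area, $F_1$ vanishes identically or changes sign.
Thus $F_1(\xi_0)=0$ and $F_1'(\xi_0)\le0$ for some $\xi_0$, which gives a
periodic polygon of mesh $O(1/d)$. If $(m_{ij})$ is the Jacobi matrix of the
iterate at this point, then $m_{12}>0$ and
$F_1'(\xi_0)=(m_{11}+m_{22}-2)/m_{12}$. The trace therefore lies in $(1,2]$.

A change of the curvature at one vertex that keeps the vertices and tangents
fixed multiplies the return matrix by a shear. As long as $m_{12}\ne0$, the
trace is a non-constant affine function of this curvature. So an arbitrarily
small perturbation puts the trace in $(1,2)$.

Next move the vertices slightly and deform the boundary so that it passes
through the new vertices with normals along the bisectors of the new polygon.
A violation of~(c) is an analytic equation for the vertices. It is not an
identity, because one of the points $x_{j\pm1}$ differs from $x_i$ and $x_l$,
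and moving it turns the normal at~$x_j$. Thus (c) can be achieved, and
$\mathfrak O$ is dense.

Finally, cover $\mathfrak O$ by countably many open sets on which the polygon
varies continuously. An elliptic matrix has $m_{12}\ne0$, so on each of these
sets the level sets of the trace are nowhere dense. Removing countably many
of them secures~(b). It remains to let $\rho$ run over $1/n$.
\end{proof}

From now until the end of Section~\ref{sec:sep}, $\Om$, $\ga$, $\Gamma$ and
$K$ are as in Theorem~\ref{thm:sep}, and $0\in\Om$. We denote by $\nu$ the
outer normal, by $s$ the arc length, and by $s_j$ its value at~$x_j$. Let
$\delta>0$ be the small absolute constant specified in
Appendix~\ref{sec:app}, and fix an integer $N\ge4/\delta$. Choose
$w\in C^\infty(\pa\Om)$ that is positive off the vertices and equals
$(s-s_j)^{2N}$ near each~$x_j$. Let $\Om_t$ be the domain bounded by the
curve $x+tw(x)\nu(x)$, $x\in\pa\Om$, and regard $w$ also as a function on
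that curve. The domains $\Om_t$ increase with $t\ge0$, and $\ga$ is an
admissible polygon of each of them, with the same linearized return map.

Below, $k$ is a large parameter and $0\le t\le2/k$. All estimates are uniform
in $t$ and hold for sufficiently large~$k$. A quantity is \emph{negligible},
or $O(k^{-\infty})$, if it is $O(k^{-M})$ for every~$M$. For
$\phi\in W_2^2(\Om_t)$ vanishing on the boundary, put
\[
   S(\phi):=\int_{\pa\Om_t}w\,|\pa_\nu\phi|^2\,ds .
\]
Let $p$ be bounded and supported in~$K$. The eigenvalues of $T(\Om_t,p)$ can
be arranged in analytic branches $\la(t)$ with orthonormal
eigenfunctions~$\phi$ \cite[Ch.~VII]{Ka}, and Hadamard's variational formula
gives
\begin{equation}\label{eq:had}
   \tfrac12S(\phi)\le-\dot\la\le S(\phi).
\end{equation}
We also recall that Rellich's identity, with the multiplier $x\cdot\nabla$,
yields
\begin{equation}\label{eq:rel}
   \|\pa_\nu\phi\|\asymp k\|\phi\|\quad\text{whenever}\quad
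   \phi|_{\pa\Om_t}=0,\quad\|(\Delta+k^2)\phi\|=O(\|\phi\|).
\end{equation}

\begin{theorem}\label{thm:quasi}
There is a sequence $k_n=2\pi n/|\ga|+O(1)$ such that, for $k=k_n$ and
$t\in[0,2/k]$, there are a real number $\mu=\om^2=k^2+O(k^{1-N})$ and a
function $u\in C^\infty(\overline{\Om_t})$ with the following properties:
\begin{itemize}
\item[(i)] $\|u\|=1$, $u$ vanishes on $\pa\Om_t$ and on $K$, and
$(u,\bar u)$ is negligible;
\item[(ii)] $(-\Delta+q_0-\mu)u$ is negligible with all its derivatives;
\item[(iii)] near each $x_j$, up to a term negligible with all derivatives,
\[
   \pa_\nu u=k^{5/4}e^{i\om\varphi_j(s)}A_j(s),\qquad
   \varphi_j(s_j)\in\bR,\quad\varphi_j'(s_j)=\cos\theta_j,
\]
where each derivative of $\varphi_j$, $A_j$ and $1/A_j$ is bounded uniformly
in $k$ and~$t$.
\end{itemize}
\end{theorem}

\begin{proof}
This is the classical Gaussian beam construction along a stable reflected
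trajectory~\cite{BB,Ra}. We go through it to exhibit the role of $q_0$
and~$t$.

Let $\varphi$ and $A$ be formal series in $s-s_j$ with $\varphi(s_j)$ real,
$\varphi'(s_j)=\cos\theta_j$ and $\Im\varphi''(s_j)>0$. Solving the eikonal
and transport equations in Taylor series along the line $x_jx_{j+1}$, one
gets a formal solution $e^{i\om\Phi}\sum\om^{-l}A^{(l)}$ of
$(-\Delta+q_0-\om^2)u=0$ with boundary value $e^{i\om\varphi}A$ at~$x_j$.
Here $\Im\Phi$ is comparable to the squared distance from the line. The
boundary value at $x_{j+1}$, with the opposite sign, is the datum for the
next side.

After a full turn the graph of $\varphi'$ is transformed by the return map.
Since $e^{il\al}\ne1$ for $l\ne0$, this map has a formal invariant curve
tangent to the eigenline with $\Im\varphi''>0$. The corresponding phase
returns as $\varphi+|\ga|$. The amplitude returns as $\sum\om^{-l}M_lA$,
where $M_0$ is triangular on the powers of $s-s_j$ with diagonal entries
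$e^{i(\be_0+l\al)}$, $l\ge0$, for a real $\be_0$ and a suitable sign
of~$\al$. The potential $q_0$ enters only $M_1,M_2,\dots$. As $e^{i\be_0}$ is
a simple eigenvalue of $M_0$, there is a formal eigenvector with non-zero
constant term and with eigenvalue $e^{i\be(\om)}$, where
$\be(\om)\sim\sum\be_l\om^{-l}$.

Determine $\om$ from $\om|\ga|+\be(\om)=2\pi n$, sum the series by Borel's
lemma, cut the beams off near the sides, and add them. After normalizing and
removing the negligible boundary values we obtain~$u$. Symmetry of the
operator makes $\Im\om$ negligible, and we drop it. The normal derivatives of
the two beams meeting at a vertex add up to leading order, which gives~(iii).
Integration by parts, tangential near the vertices, shows that
$(u,\bar u)$ is negligible.

All coefficients depend smoothly on $t$, and $\be_0$ does not depend on it.
Let $k_n$ be the value of $\om$ for $t=0$, and let $u_0$ be the corresponding
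sum of beams, which is defined in a neighbourhood of~$\overline\Om$. Then
$\om=k+O(1/k)$ and $|(u_0,u)|\to1$. Near $x_j$ on $\pa\Om_t$ we have
$|u_0|\le Ctw\,k^{5/4}e^{-ck(s-s_j)^2}+O(k^{-\infty})$, so that
$\|u_0\|_{L_2(\pa\Om_t)}=O(k^{-N})$. Green's formula and \eqref{eq:rel} now
give $(\mu-k^2)(u_0,u)=O(k^{1-N})$.
\end{proof}

The next result says that, along a subsequence, there are no further modes
that concentrate at the vertices and have nearly the same energy.

\begin{theorem}\label{thm:two}
There is an infinite set $\cK\subset\{k_n\}$ with the following property. For
every $C_0$ and all large $k\in\cK$, a space of functions
$\phi\in W_2^2(\Om_t)$ that vanish on $\pa\Om_t$ and satisfy
\begin{equation}\label{eq:slow}
   \|(\Delta+k^2)\phi\|\le C_0\|\phi\|,\qquad
   S(\phi)\le C_0k^{5-N}\|\phi\|^2
\end{equation}
has dimension at most two.
\end{theorem}

\section{Proof of Theorem~\ref{thm:sep}}\label{sec:sep}

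We need three lemmata. The first shows that an eigenfunction present in $K$
responds to the motion of the boundary. It is an observability estimate of
the kind introduced in~\cite{BLR}.

\begin{lemma}\label{lem:obs}
There is $C_1$ such that, for every bounded real $p$ supported in $K$ and
every normalized eigenfunction $\phi$ of $T(\Om_t,p)$ with eigenvalue
$\la\in[k^2-1,k^2+1]$,
\[
   \|\phi\|^2_{L_2(K)}\le C_1k^{-2}S(\phi)+O(k^{-\infty}).
\]
The constant $C_1$ does not depend on~$p$. The remainder and the threshold
for $k$ depend on $p$ only through $\sup|p|$.
\end{lemma}

\begin{proof}
In this proof $\om=\sqrt\la$ and $\psi=\pa_\nu\phi$. We use
pseudodifferential operators on the boundary with the small parameter
$1/\om$, see~\cite{Zw}. We also use H\"ormander's estimate~\cite{Hor1}: an
operator on the line with kernel $e^{i\om\Phi(y,y')}A(y,y')$, where $\Phi$ is
real, $A\in C_c^\infty$ and $\pa_y\pa_{y'}\Phi\ne0$, has norm
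$O(\om^{-1/2})$ in $L_2$.

Call a point $(s,\si)\in T^*\pa\Om$ \emph{controlled} if
\begin{equation}\label{eq:ctrl}
   \|B\psi\|\le C\bigl(S(\phi)^{1/2}+\|p\phi\|\bigr)+O(k^{-\infty})
\end{equation}
for some operator $B$ elliptic at this point, with $C$ independent of~$p$.
Points with $w(s)>0$ are obviously controlled.

Let $\theta^0$ be a unit vector such that the line through a vertex $x_j$ in
the direction $\theta^0$ meets $\pa\Om$ again at a point $y$ that is not a
vertex. Let $\si^0$ be the tangential component of $\theta^0$ at~$x_j$. We
claim that $(s_j,\si^0)$ is controlled. The transport equations
$2i\theta\cdot\nabla A_l=(-\Delta+q_0)A_{l-1}$, $A_0=1$, give functions
$e_\theta=e^{i\om\theta\cdot x}A(x,\theta)$, $A\sim\sum\om^{-l}A_l$, for
which $(-\Delta+q_0-\la)e_\theta$ is negligible. By Green's formula,
\begin{equation}\label{eq:green}
   (\cT\psi)(\theta):=\om^{1/2}\int_{\pa\Om_t}\psi\,\bar e_\theta\,ds
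   =\om^{1/2}\int_Kp\phi\,\bar e_\theta\,dx+O(k^{-\infty}).
\end{equation}
Let $\chi(\theta)$ and $\chi_0(s)$ be cut-off functions with small supports,
equal to $1$ near $\theta^0$ and~$s_j$. By H\"ormander's estimate, $\chi\cT$
is bounded on functions supported near $x_j$ or near~$y$. The same estimate,
applied on lines perpendicular to $\theta^0$, bounds the right-hand side of
\eqref{eq:green}, multiplied by $\chi$, by $C\|p\phi\|+O(k^{-\infty})$ in
$L_2(S^1)$. Hence
\[
   \|\chi_0\cT^*\chi^2\cT\psi\|\le C\|p\phi\|+O(k^{-\infty}).
\]
The kernel of the operator on the left is
\[
   \om\chi_0(s)\int e^{i\om\theta\cdot(x(s)-x(s'))}\chi^2(\theta)
   A(x(s),\theta)\overline{A(x(s'),\theta)}\,d\theta .
\]
It is negligible unless $x(s')$ is close to $x_j$ or to~$y$. The part near
$y$ contributes at most $CS(\phi)^{1/2}$, since $w(y)>0$. The substitution
$\si=\theta\cdot(x(s)-x(s'))/(s-s')$ turns the part near $x_j$ into a
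pseudodifferential operator elliptic at $(s_j,\si^0)$. This proves the claim.

Let $\Sigma$ be the compact set of points $(s,\si)$ such that $\si$ is the
tangential component of a unit vector pointing from $x(s)$ to a point of~$K$.
If $(s_j,\si)\in\Sigma$, the corresponding chord is not a side of~$\ga$. By
condition~(c), either this chord or its billiard reflection at $x_j$ ends at
a point that is not a vertex. Thus all points of $\Sigma$ are controlled. By
the elliptic estimate and a partition of unity, \eqref{eq:ctrl} holds with an
operator $B$ that is microlocally the identity near~$\Sigma$.

Hadamard's parametrix~\cite[\S17.4]{Hor3} is a kernel $G(x,y)$ with
$(-\Delta_y+q_0-\la)G=\delta_x+O(k^{-\infty})$. Off the diagonal it equals
$\om^{-1/2}e^{i\om|x-y|}$ times a symbol of order zero. It differs from the
free outgoing Green function by $O(\om^{-1})$, and so defines an operator of
norm $O(\om^{-1})$ in $L_2(\Om_t)$. For $x\in K$,
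\[
   \phi(x)=\int_{\pa\Om_t}G(x,y)\psi(y)\,ds-\int_KG(x,y)(p\phi)(y)\,dy
   +O(k^{-\infty}).
\]
The first integral changes negligibly if $\psi$ is replaced by $B\psi$. By
H\"ormander's estimate it is an operator from $L_2(\pa\Om_t)$ to $L_2(K)$ of
norm $O(\om^{-1})$. Therefore
\[
   \|\phi\|_{L_2(K)}\le Ck^{-1}\bigl(S(\phi)^{1/2}+\|p\phi\|\bigr)
   +O(k^{-\infty}),
\]
and the term with $p\phi$ is absorbed by the left-hand side for large~$k$.
\end{proof}

Put $a:=k^{2-N}$, so that $\mu=k^2+o(a)$. Let $n_p(t)$ be the number of
eigenvalues of $T(\Om_t,p)$ not exceeding $k^2+2a$, and let $1_K$ be the
indicator of~$K$.

\begin{lemma}\label{lem:t}
There is $\eta>0$ with the following property. Let $\bp_1,\bp_2$ be brackets
of width at most $\eta$ supported in $K$, and let $L>0$. Then there is an
integer $D$ such that for every large $k\in\cK$ one can find $t\in[0,1/k]$
for which
\begin{itemize}
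\item[(i)] each of the four operators $T(\Om_t,p_i^\pm)$ has exactly two
eigenvalues in $J:=[k^2-3a,k^2+3a]$, and they equal $\mu+O(k^{-\infty})$;
\item[(ii)] $n_{p_i^-}(t)=n_{p_i^+}(t)$ for $i=1,2$;
\item[(iii)] $T(\Om_t,p_2^--L1_K)$ has at most $n_{p_2^-}(t)+D$ eigenvalues
not exceeding $k^2+a$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Om\subset\Om_t\subset(1+C/k)\Om$. So if $\la_m(\Om_t,p)\in J$ for
some $t\in[0,2/k]$, then the $m$-th Dirichlet eigenvalue of $-\Delta$ in
$\Om$ lies within $C'k$ of~$k^2$. By Weyl's law with the remainder
$O(\la^{1/2})$ (see~\cite{Ph} and \cite[\S17.5]{Hor3}), there are at most
$C_2k$ such indices~$m$. Here $C_2$ does not depend on $p$ once $k$ is large.

The functions $u$ and $\bar u$ are quasimodes of $T(\Om_t,p)$ because $pu=0$.
Hence there are always at least two eigenvalues negligibly close to~$\mu$. If
$J$ contains three eigenvalues, then by Theorem~\ref{thm:two} and
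\eqref{eq:had} one of them satisfies $|\dot\la|>k^{5-N}$. The eigenvalues are
monotone in $t$, so that
\[
   \int_0^{1/k}\sum_{\la_m\in J}|\dot\la_m|\,dt\le6aC_2k .
\]
Thus (i) fails only on a set of measure $O(k^{-2})$.

Let $\eta'>0$ and $\tau:=2C_1\eta'k^{-2}$. Consider the path of operators
\[
   T\bigl(\Om_{t+\si\tau},\,p-(1-\si)\eta'1_K\bigr),\qquad0\le\si\le1 .
\]
By \eqref{eq:had} and Lemma~\ref{lem:obs}, the $\si$-derivative of an
eigenvalue lying in $[k^2-1,k^2+1]$ is at most
$\eta'\|\phi\|^2_{L_2(K)}-\frac12\tau S(\phi)\le O(k^{-\infty})$.
Consequently,
\begin{equation}\label{eq:comp}
   \#\{m:\la_m(\Om_t,p-\eta'1_K)\le k^2+a\}\le n_p(t+\tau).
\end{equation}
The function $n_p$ is non-decreasing and grows by at most $C_2k$ on
$[0,2/k]$, whence
\begin{equation}\label{eq:avg}
   \int_0^{1/k}\bigl(n_p(t+\tau)-n_p(t)\bigr)\,dt\le\frac{2C_1C_2\eta'}k .
\end{equation}

Set $\eta:=(8C_1C_2)^{-1}$, and take $\eta'=\eta$ and $p=p_i^+$. By
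\eqref{eq:avg}, $n_p(t+\tau)=n_p(t)$ outside a set of measure at most
$1/(4k)$. If (i) also holds, then \eqref{eq:comp} and the inequalities
$p_i^+-\eta1_K\le p_i^-\le p_i^+$ give~(ii). Taking $\eta'=L$, $p=p_2^-$ and
$D\ge8C_1C_2L$, we obtain (iii) outside another set of measure at most
$1/(4k)$. All the excluded sets together have measure less than $1/k$.
\end{proof}

The third lemma constructs the deformation that launches a beam
along~$\Gamma$. For a real vector field $X$ we put
$\cA:=X\cdot\nabla+\frac12\operatorname{div}X$.

\begin{lemma}\label{lem:beam}
Fix a real $p\in C^\infty(\bR^2)$ supported in $K$ and positive integers $D$
and~$M$. For large $k=k_n$ there is a normed space of dimension $D+1$ of
smooth functions on $\overline{\Om_t}$ whose unit vectors $b$ have the
following properties, uniformly in $b$:
\begin{itemize}
\item[(i)] $\int F|b|^2\,dx=\int_\Gamma F\,ds+o(1)$ for each continuous $F$
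supported in~$K$;
\item[(ii)] there are a real vector field $X$ vanishing near $K$ and a
function $\Phi$ in the domain of $T(\Om_t,p)$ such that $\Phi=b$ on $K$ and
\[
   \bigl(T(\Om_t,p)-\mu\bigr)\Phi=[\cA,-\Delta+q_0]u+O(k^{-M})
   \quad\text{in }L_2(\Om_t).
\]
Moreover, $\|\Phi\|=O(k^C)$ and $\|X\|_{C^l}=O(k^{C+l})$ for all $l$, with
some constant~$C$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose Cartesian coordinates $(y_1,y_2)$ in which $\Gamma$ lies on the axis
$y_2=0$. Put $z=\om^{1/2}y_2$, and look for $b$ as a finite sum
\[
   b=\om^{1/4}e^{i\om y_1}\sum_l\om^{-l/2}b_l(y_1,z).
\]
After expanding $q_0+p$ in powers of $y_2$, the equation
$(-\Delta+q_0+p-\mu)b=0$ takes the form $(2i\pa_{y_1}+\pa_z^2)b_l=r_l$. Here
$r_0=0$, and $r_l$ is linear in the preceding terms and their
$y_1$-derivatives, with coefficients polynomial in~$z$. These equations can
be solved in the class of polynomials in $z$ multiplied by
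$\exp(-z^2/(2+2iy_1))$. We prescribe $b_l(0,\cdot)=0$ for $l\ge1$ and
$b_0(0,z)=P(z)e^{-z^2/2}$, where $P$ is any polynomial of degree at most~$D$.
With sufficiently many terms, $b$ solves the equation up to $O(k^{-M})$. We
define the norm of $b$ as that of $b_0(0,\cdot)$ in $L_2(\bR)$. Since
$\|b_0(y_1,\cdot)\|$ does not depend on $y_1$, (i) follows.

On $\pa\Om_t$ the function $b$ is exponentially small away from the two
endpoints of~$\Gamma$. Near an endpoint $x_j$ put
$\zeta=\om^{1/2}(s-s_j)$ and write
\[
   b=e^{i\om\si(s-s_j)}\be(\zeta),\qquad
   \pa_\nu u=e^{i\om\cos\theta_j(s-s_j)}U(\zeta),
\]
where $|\si|=|\cos\vartheta_j|$ and
$|\be^{(l)}(\zeta)|\le C_lk^{1/4}e^{-c\zeta^2}$. Let $\chi$ be a real cut-off
function equal to $1$ for $|\zeta|\le\Lambda$ and to $0$ for
$|\zeta|\ge2\Lambda$, obtained by dilating a fixed one. Here
$\Lambda^2=C_3\log k$, with $C_3$ so large that $(1-\chi)b=O(k^{-M-2})$ in
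$C^2$ on the boundary. By Theorem~\ref{thm:quasi}(iii), on the support of
$\chi$ we have $|U|\ge k^{-C}$ and $|U^{(l)}|\le C_l\Lambda^l|U|$. Define a
real function $h$ on $\pa\Om_t$ by
\[
   h:=2\Re\bigl(\chi b/\pa_\nu u\bigr)
\]
near both endpoints, and by $h:=0$ elsewhere. Then
$\|h\|_{C^l}=O(k^{C+l})$ and
\begin{equation}\label{eq:h}
   h\,\pa_\nu u=\chi b+e^{i\om\varsigma(s-s_j)}\chi\bar\be\,U/\bar U,
   \qquad\varsigma:=2\cos\theta_j-\si .
\end{equation}
Since $\Gamma$ is steep, $\varsigma>1$.

The last term in \eqref{eq:h} is therefore the boundary value of an
evanescent wave. Indeed, let $Z$ be $\om$ times the distance to $\pa\Om_t$.
After conjugation by $e^{i\om\varsigma(s-s_j)}$, the operator
$\om^{-2}(-\Delta+q_0-\mu)$ becomes $-\pa_Z^2+\varsigma^2-1$ plus an
asymptotic series in positive powers of $\om^{-1/2}$. The terms of this
series are differential operators in $\zeta$ and $Z$ with polynomial
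coefficients. We solve the resulting equations successively in the class of
polynomials in $Z$ multiplied by $\exp(-Z\sqrt{\varsigma^2-1})$, with
coefficients supported in $|\zeta|\le2\Lambda$. The first term carries the
boundary value, and the others vanish at $Z=0$. Each step gains $\om^{-1/2}$,
up to a power of $\log k$. Truncating the series, cutting it off at a fixed
small distance from the boundary, and adding the contributions of both
endpoints, we get a function $e$ such that
\[
   e=0\text{ on }K,\qquad(-\Delta+q_0-\mu)e=O(k^{-M}),\qquad
   e=h\,\pa_\nu u-\chi b\text{ on }\pa\Om_t .
\]

Let $X$ be the extension of $h\nu$ that is constant along the normals,
multiplied by a fixed cut-off function vanishing near~$K$. Then
$\cA u=h\,\pa_\nu u$ on $\pa\Om_t$, so $b+e-\cA u$ has the boundary value
$(1-\chi)b$. Subtracting an extension of this value that vanishes on $K$ and
is $O(k^{-M-2})$ in $C^2$, we obtain~$\Phi$. Finally,
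Theorem~\ref{thm:quasi}(ii) shows that
$-(-\Delta+q_0-\mu)\cA u=[\cA,-\Delta+q_0]u+O(k^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take $\eta$ from Lemma~\ref{lem:t}, and put
\[
   p_1:=p_1^+,\qquad p_2:=p_2^-,\qquad V:=p_2-p_1,\qquad
   c_0:=\int_\Gamma V\,ds>0 .
\]
Choose $L$ so that $L^{-1}\int_\Gamma V^2\,ds\le c_0/2$. For large
$k\in\cK$, let $D$ and $t$ be given by Lemma~\ref{lem:t}, and put
$n_i:=n_{p_i^\pm}(t)$. As $k\to\infty$, we have $\Om_t\to\Om$ in $\fD$ and
$n_i\to\infty$.

If $n_1<n_2$, then
$\la_{n_2}(\Om_t,p_2^+)\le k^2+2a<\la_{n_2}(\Om_t,p_1^-)$, so that $\Om_t$
already separates the brackets. The case $n_1>n_2$ is symmetric. We may thus
assume that $n_1=n_2=:n$. The two eigenvalues in $J$ then have the indices
$n-1$ and $n$ for both $p_1$ and~$p_2$.

\emph{Choice of the beam.} Let $\cE$ be the span of $u$ and $\bar u$, and let
$\Pi$ be the orthogonal projection onto~$\cE$. Let $\hat T_i$ be the operator
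equal to $\mu$ on $\cE$ and to the compression of $T(\Om_t,p_i)$ on
$\cE^\perp$. It differs from $T(\Om_t,p_i)$ by an operator of negligible
norm, and $\hat T_2-\hat T_1=V$ because $u$ vanishes on~$K$. Let $R_i$ be
$(\hat T_i-\mu)^{-1}$ on $\cE^\perp$ and zero on~$\cE$. By
Lemma~\ref{lem:t}(i), $\|R_i\|\le1/(2a)$.

On $\cE^\perp$ the operator $\hat T_2$ has $n-2$ eigenvalues below~$\mu$,
while $\hat T_2-L1_K$ has at most $n-2+D$ by Lemma~\ref{lem:t}(iii). By the
Birman--Schwinger principle, $1_KR_21_K$ has at most $D$ eigenvalues greater
than $1/L$. Apply Lemma~\ref{lem:beam} with $p=p_1$ and $M=3N$, and choose a
unit vector $b$ such that $Vb$ is orthogonal to the corresponding
eigenvectors. Then
\begin{equation}\label{eq:b}
   (Vb,b)-(R_2Vb,Vb)\ge(Vb,b)-L^{-1}\|Vb\|^2\ge c_0/2+o(1).
\end{equation}

\emph{The second deformation.} Let $X$ and $\Phi$ correspond to this $b$, and
put $\Om^\eps:=(\mathrm{id}+\eps X)(\Om_t)$ with $\eps=k^{-N_1}$. If the
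constant $N_1$ is large enough, then $\Om^\eps$ lies in the given
neighbourhood of $\Om$ for all large~$k$. The unitary map
\[
   \phi\mapsto\det(I+\eps\nabla X)^{1/2}\,\phi\circ(\mathrm{id}+\eps X)
   =\phi+\eps\cA\phi+\dots
\]
transforms $T(\Om^\eps,p_i)$ into
\[
   T(\Om_t,p_i)+\eps B_1+\eps^2B_2+O(\eps^3k^C),\qquad
   B_1=[\cA,-\Delta+q_0],
\]
the remainder being measured from $W_2^2$ to~$L_2$. The symmetric operators
$B_1$ and $B_2$ have real coefficients. They do not depend on $i$, since $X$
vanishes near~$K$. Here and below, the exponents $C$ are independent
of~$N_1$.

Replace $T(\Om_t,p_i)$ by $\hat T_i$, for which $\mu$ is a double eigenvalue
at distance at least $2a$ from the rest of the spectrum. Expanding the
resolvent on the circle of radius $a$ about $\mu$, as in
\cite[Ch.~II, \S2]{Ka}, we obtain
\begin{multline*}
   \Sigma_i:=\la_{n-1}(\Om^\eps,p_i)+\la_n(\Om^\eps,p_i)\\
   =2\mu+\eps\tr B_1\Pi+\eps^2\bigl(\tr B_2\Pi-\tr B_1R_iB_1\Pi\bigr)
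   +O(\eps^3k^C)+O(k^{-\infty}).
\end{multline*}
For large $N_1$ the remainders are $o(\eps^2)$. Put $f:=B_1u$. The operators
$R_i$ commute with complex conjugation and $(u,\bar u)$ is negligible, so
\[
   \Sigma_2-\Sigma_1=2\eps^2\bigl((R_1-R_2)f,f\bigr)+o(\eps^2).
\]
By Lemma~\ref{lem:beam}(ii), $R_1f=(I-\Pi)\Phi+O(k^{N-M})$, and hence
$R_1f=b+O(k^{-2N})$ in $L_2(K)$. The identity
$R_1-R_2=R_1VR_1-R_1VR_2VR_1$ and the bound $\|R_2\|\le k^N$ now give
\[
   \bigl((R_1-R_2)f,f\bigr)=(Vb,b)-(R_2Vb,Vb)+o(1).
\]
In view of \eqref{eq:b}, $\Sigma_2>\Sigma_1$. Therefore
$\la_m(\Om^\eps,p_1^+)<\la_m(\Om^\eps,p_2^-)$ for $m=n-1$ or for $m=n$, that
is, $\Om^\eps$ separates the brackets at this index.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:sparse}}
\label{sec:main}

Fix a countable family of cut-off functions $\chi\in C_c^\infty(\bR^2)$,
$0\le\chi\le1$, such that for every compact set and every neighbourhood of it
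some $\chi$ equals $1$ on the set and is supported in the neighbourhood. Call
a bracket \emph{rational} if it has the form $(\chi P^-,\chi P^+)$, where
$P^\pm$ are polynomials with rational coefficients. There are countably many
rational brackets. By the Weierstrass theorem, a continuous function
supported in the interior of a compact set $K$ lies in rational brackets of
arbitrarily small width supported in~$K$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For rational brackets $\bp_1,\bp_2$ and an integer $n$, let
$\fG(\bp_1,\bp_2,n)$ be the set of domains that separate them at some index
$m\ge n$. This set is open, because the eigenvalues depend continuously on
the domain. Hence its boundary is nowhere dense. Let $\fD_0$ consist of the
domains that belong to the residual set of Lemma~\ref{lem:poly} and lie on
none of these countably many boundaries. Then $\fD_0$ is residual.

Let $\Om\in\fD_0$, and let $v_1,v_2\in C_c(\Om)$ be distinct. Choose a
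compact set $K\subset\Om$ containing both supports in its interior. The Radon
transform of $v_2-v_1$ is continuous and not identically zero. After
interchanging $v_1$ and $v_2$ if necessary, it is positive on a non-empty
open set of lines. These lines meet $K$, so their angles with $\pa\Om$ are
bounded away from zero. As the mesh of an admissible polygon tends to zero,
its vertices become dense in $\pa\Om$ and the angles $\theta_j$ tend to zero.
Hence there is an admissible polygon that contains $K$ in its interior and
has a steep diagonal $\Gamma$ with $\int_\Gamma(v_2-v_1)\,ds>0$.

Take $\eta$ from Theorem~\ref{thm:sep}. Choose rational brackets supported in
$K$, with $p_i^-\le v_i\le p_i^+$, whose widths are less than $\eta$ and so
small that $\int_\Gamma(p_2^--p_1^+)\,ds>0$. By Theorem~\ref{thm:sep}, $\Om$
belongs to the closure of $\fG(\bp_1,\bp_2,n)$ for every~$n$. Since it is not
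on the boundary of this set, it belongs to the set itself. Thus $\Om$
separates $\bp_1$ and $\bp_2$ at infinitely many indices $m$, and for each of
them $\la_m(\Om,v_1)\ne\la_m(\Om,v_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Enumerate the pairs of rational brackets that $\Om$ separates at infinitely
many indices. Choose inductively $m_i\ge M_i$, $m_i>m_{i-1}$, so that $\Om$
separates the $i$-th pair at the index~$m_i$. We have just shown that any two
distinct functions $v_1,v_2\in C_c(\Om)$ lie in the brackets of one of these
pairs, say the $i$-th. Then $\la_{m_i}(\Om,v_1)\ne\la_{m_i}(\Om,v_2)$.
\end{proof}

We close with an example showing that $\fD_0$ cannot be replaced by~$\fD$.

\begin{example}\label{ex}
Let $q_0=0$, and let $\Om\in\fD$ be invariant under an isometry
$\iota\ne\mathrm{id}$ of the plane. For every $v\in C_c(\Om)$, the operators
$T(\Om,v)$ and $T(\Om,v\circ\iota)$ are unitarily equivalent, while in
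general $v\ne v\circ\iota$. So the conclusion of Theorem~\ref{thm:main} fails
for discs, ellipses, and all other domains with a symmetry.
\end{example}

We do not know whether symmetry is the only obstruction, and our proof does
not exhibit a particular domain in~$\fD_0$. The proof is also specific to the
plane: Lemma~\ref{lem:t} relies on the fact that the mean spacing of the
eigenvalues does not tend to zero.

\appendix
\section{Proof of Theorem~\ref{thm:two}}\label{sec:app}

We use the boundary integral equation for the normal derivative, which
quantizes the billiard map; cf.~\cite{HZ}. Put $Y:=k^\delta$. Let $\cK$
consist of those $k=k_n$ for which
\begin{equation}\label{eq:dio}
   |e^{il\al}-1|\ge Y^{-3}\qquad\text{for }1\le l\le Y^3 .
\end{equation}
If $Q$ is the denominator of a convergent of $\al/2\pi$, then
$|e^{il\al}-1|\ge2/Q$ for $1\le l<Q$. Thus \eqref{eq:dio} holds whenever
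$Q/2\le Y^3<Q$, and $\cK$ is infinite.

In this appendix $O(*)$ stands for a term of $L_2$-norm $O(k^{-1/4}Y^C)$,
where the exponent $C$ is an absolute constant. We fix $\delta$ so small that
all the terms of this kind occurring below are $O(Y^{-4})$.

Let $\phi$ satisfy \eqref{eq:slow} and $\|\phi\|=1$, and put
$\psi:=\pa_\nu\phi$. Outside the arcs $|s-s_j|\le Yk^{-1/2}$ we have
$w\ge ck^{2N\delta-N}$. Since $N\delta\ge4$, the $L_2$-norm of $\psi$ there
is $O(k^{-3/2})$. Define
\[
   f_j(z):=k^{-5/4}\psi(s_j+k^{-1/2}z)\quad\text{for }|z|\le Y,\qquad
   f_j(z):=0\quad\text{for }|z|>Y .
\]
By \eqref{eq:rel},
\begin{equation}\label{eq:norm}
   \sum_j\|f_j\|^2\asymp1 .
\end{equation}

\emph{The integral equation.} Green's formula with the kernel
$G_0=\frac i4H_0^{(1)}(k|x-y|)$ and the jump relation for the single layer
give
\[
   \psi(x)=\int_{\pa\Om_t}F(x,y)\psi(y)\,ds+O(k^{1/2})
   \quad\text{in }L_2(\pa\Om_t),
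\]
where
\[
   F(x,y)=-\frac{ik}2H_1^{(1)}(k|x-y|)\,\frac{(x-y)\cdot\nu(x)}{|x-y|}.
\]
Indeed, the remainder is $2\pa_\nu g$, where $g$ is the convolution of $G_0$
with $-(\Delta+k^2)\phi$. We have $\|g\|_{W_2^1}=O(1)$ and
$\|g\|_{W_2^2}=O(k)$, and the trace inequality applies.

Since $|F(x,y)|\le C(1+(k|x-y|)^{1/2})$, the part of $\psi$ outside the arcs
and the interaction of an arc with itself contribute $O(*)$ to the equation
for $f_j$ on $|z|\le Y^5$. For $l\ne j$ put $r_{jl}:=|x_j-x_l|$. Let
$\si_{jl}$ and $\si'_{jl}$ be the tangential components of
$(x_j-x_l)/r_{jl}$ at $x_j$ and at $x_l$ respectively. For $x$ and $y$ with
rescaled coordinates $z$ and $z'$ near these two vertices,
\[
   k|x-y|=kr_{jl}+k^{1/2}(\si_{jl}z-\si'_{jl}z')+Q_{jl}(z,z')
   +O(k^{-1/2}Y^{15}),
\]
where $Q_{jl}$ is a quadratic form with $\pa_z\pa_{z'}Q_{jl}\ne0$. The
asymptotics of the Hankel function now yields, on $|z|\le Y^5$,
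\begin{equation}\label{eq:f}
   f_j=\sum_{l\ne j}e^{ik^{1/2}\si_{jl}z}g_{jl}+O(*),\qquad
   g_{jl}:=e^{ikr_{jl}}M_{jl}\bigl(e^{-ik^{1/2}\si'_{jl}z'}f_l\bigr).
\end{equation}
Here $M_{jl}$ is the operator with kernel $c_{jl}e^{iQ_{jl}(z,z')}$ for some
constant $c_{jl}\ne0$. It is a multiple of a unitary metaplectic operator,
and for $l=j\pm1$ its norm is $(\sin\theta_j/\sin\theta_l)^{1/2}$.
Differentiating the kernel, we get
\begin{equation}\label{eq:g}
   \|g_{jl}\|_{L_2(\bR)}\le C,\qquad
   \|g'_{jl}\|_{L_2(-R,R)}\le CR\quad\text{for }R\ge Y .
\end{equation}

\emph{Only the sides of $\ga$ survive.} For fixed $j$ the numbers $\si_{jl}$
are distinct. By \eqref{eq:g} and integration by parts, the terms of the sum
in \eqref{eq:f} are orthogonal on $Y\le|z|\le Y^5$ up to $O(k^{-1/2}Y^C)$.
Since $f_j$ vanishes there, each $g_{jl}$ is $O(*)$ on that set.

Next substitute \eqref{eq:f} into the definition of $g_{ij}$. On
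$|z|\le Y^5$, integration by parts shows that the term with index $l$
contributes $O(*)$ unless $\si_{jl}=\si'_{ij}$. This equality is the law of
reflection for the broken line $x_lx_jx_i$. By condition~(c), $g_{ij}=O(*)$
on $|z|\le Y^5$ unless $i=j\pm1$.

Put $g_j^\pm:=\chi(z/Y)g_{j,j\mp1}$, where $\chi\in C_c^\infty(-2,2)$ equals
$1$ on $[-1,1]$. By \eqref{eq:g},
\begin{equation}\label{eq:mom}
   \|zg_j^\pm\|+\|(g_j^\pm)'\|\le CY .
\end{equation}
The preceding substitution also gives
\begin{equation}\label{eq:step}
   g_{j\pm1}^\pm=e^{ikr_{j\pm1,j}}M_{j\pm1,j}\,g_j^\pm+O(Y^{-4})
\end{equation}
in $L_2(-Y^5,Y^5)$. This relation holds in $L_2(\bR)$ as well, because
\eqref{eq:mom} implies $\|zM_{j\pm1,j}g_j^\pm\|\le CY$.

\emph{One full turn.} Iterating \eqref{eq:step} with the upper sign, we find
\begin{equation}\label{eq:turn}
   g_1^+=e^{ik|\ga|}\mathcal Mg_1^++O(Y^{-4}),
\end{equation}
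where $\mathcal M$ is the product of the operators $M_{j+1,j}$. The chord
length is the generating function of the billiard map. Hence, up to a
unimodular factor, $\mathcal M$ is the unitary metaplectic operator of the
linearized return map. That map is conjugate to a rotation, so $\mathcal M$
is metaplectically conjugate to a propagator of the harmonic
oscillator~\cite[Ch.~4]{Fo}. Thus $e^{ik|\ga|}\mathcal M$ has an orthonormal
eigenbasis $(h_l)_{l\ge0}$ with eigenvalues $\varrho e^{il\al}$, where
$|\varrho|=1$ and the sign of $\al$ is chosen suitably, and
\[
   \sum_ll\,|(g,h_l)|^2\le C\bigl(\|zg\|^2+\|g'\|^2\bigr).
\]
By \eqref{eq:mom}, the part of $g_1^+$ with $l>Y^3$ has norm $O(Y^{-1/2})$.
By \eqref{eq:dio}, at most one index $l\le Y^3$ satisfies
$|\varrho e^{il\al}-1|<\frac12Y^{-3}$, and this index does not depend
on~$\phi$. By \eqref{eq:turn}, the part of $g_1^+$ corresponding to the other
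indices $l\le Y^3$ has norm $O(Y^{-1})$.

So one linear condition on $\phi$ forces $g_1^+=o(1)$. In the same way, a
second linear condition forces $g_1^-=o(1)$. If both conditions hold, then
\eqref{eq:step} and \eqref{eq:f} give $f_j=o(1)$ for all $j$, which
contradicts \eqref{eq:norm}. A space of dimension three contains a unit
vector satisfying both conditions, and the theorem follows.\qed

\end{document}
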